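\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=28mm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Realizing algebraic complexes over metacyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every algebraic $2$--complex over a finite metacyclic group comes from a presentation with at most three generators. Hence all these groups have the D(2) property, among them the quaternion groups $Q_{4n}$ of every order.
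\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Call a finite connected cell complex a \emph{D(2)--complex} if its cohomology vanishes above dimension $2$ for every local coefficient system. Wall's D(2)--problem, which dates from 1965, asks whether such a complex must have the homotopy type of a finite $2$--complex \cite{Wall}. Counterexamples appeared in 2026 \cite{OpenAI,BBMN,Ivanov}. Their fundamental groups are infinite, so they leave open the question for finite groups.

\begin{definition}
A group $G$ has the \emph{D(2) property} when each D(2)--complex with fundamental group $G$ has the homotopy type of a finite $2$--complex.
\end{definition}

Finite abelian groups have this property, by work of Browning \cite{Browning}. Johnson proved it for the dihedral groups of order $4n+2$ \cite{Johnson}. Mannan and O'Shea \cite{MO} settled the remaining dihedral groups, by showing that over $\Z[D_{4n}]$ the stable class $\Omega_3(\Z)$ of second homotopy modules has only one minimal element. Hambleton later treated all finite subgroups of $SO(3)$ \cite{Hambleton}.

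Dihedral groups are \emph{metacyclic}: they have a cyclic normal subgroup with cyclic quotient. For other nonabelian metacyclic groups the results have been partial. Johnson \cite{JohnsonMeta} proved the D(2) property for $C_p\rtimes C_q$, with $p$ prime and $q\mid p-1$, under two hypotheses on class groups, each of which can fail. The recent criterion of Evans and S\'anchez Gal\'an \cite{ES} for $q=3$ is also conditional.

The quaternion groups $Q_{4n}$ were long regarded as a likely source of counterexamples, because the number of their minimal algebraic complexes grows faster than exponentially with $n$ \cite{NichCanc}. The D(2) property is known for $n\le5$ by work of Johnson, for $n=7$ by work of Mannan--Popiel and Nicholson \cite{MP,NichPer}, and for $n=6,8$ by work of Hofmann and Nicholson \cite{HN}. The last paper gives the history and conjectures that the property holds for all $n$.

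We use the following algebraic form of the problem. The terms in it are recalled in \S\ref{compare}.

\begin{theorem}[Johnson \cite{Johnson}; see also \cite{Mannan}]\label{realization}
A finite group $G$ has the D(2) property if and only if every algebraic $2$--complex over $G$ is chain homotopy equivalent to the complex of a finite presentation of $G$.
\end{theorem}

Our main result supplies these presentations for every finite metacyclic group.

\begin{thmA}
Every algebraic $2$--complex over a finite metacyclic group $G$ is chain homotopy equivalent to the complex of a presentation of $G$ with at most three generators.
\end{thmA}

By Theorem \ref{realization} this yields:

\begin{thmB}
Every finite metacyclic group has the D(2) property. In particular $Q_{4n}$ has it for every $n$.
\end{thmB}

This proves the first assertion of the conjecture in \cite{HN}. Its second assertion, that presentations of a specified two--generator shape suffice, is not addressed here.

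The method also generalizes the cancellation theorem of \cite{MO}, and applies to some groups which are not solvable. For $d$ prime to $|G|$, the \emph{Swan module} $(d,\Sigma)$ is the ideal of $\Z[G]$ generated by $d$ and $\Sigma=\sum_{g\in G}g$.

\begin{thmC}
Let $\Gamma=\langle X\mid R\rangle$ be a finite group with $|X|=|R|<\infty$, let $w\in\Gamma$, and suppose that $G=\Gamma/\ncl{w}$ has $H_2(G)\ne0$. Then $G$ has the D(2) property.

Suppose also that $w$ is central, lies in $[\Gamma,\Gamma]$ and has order $h$. Then:
\begin{enumerate}
\item[(i)] The chain homotopy types of algebraic $2$--complexes over $G$ of least Euler characteristic correspond bijectively to the classes $\lambda\in(\Z/h)^\times/\{\pm1\}$, through the presentations $\langle X\mid R,w^\lambda\rangle$.
\item[(ii)] The number of minimal modules in $\Omega_3(\Z)$ is the index in $(\Z/h)^\times$ of the subgroup formed by the residues of those $d$ with $(d,\Sigma)$ stably free. Each higher level of $\Omega_3(\Z)$ contains exactly one module.
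\end{enumerate}
\end{thmC}

All the hypotheses hold for any finite metacyclic group with $H_2(G)\neq0$, with $h=|H_2(G)|$ (Lemma \ref{cover}). For $D_{4n}$ we have $h=2$, and (ii) becomes \cite[Theorem A]{MO}. They also hold with $h=2$ for $\mathrm{PSL}_2(p)$, where $p$ is any odd prime, since $\SL_2(p)$ has a presentation with equally many generators and relators \cite{CR}. So these groups have both the D(2) property and cancellation in $\Omega_3(\Z)$.

Comparing complexes by localizing at the order of $G$ goes back to Browning \cite{Browning}; see also \cite{Gruenberg,GL,Latiolais}. Sections \ref{compare} and \ref{isom} set up a version of that method. Strong approximation with congruence conditions, used to preserve $k$--invariants, also appears in \cite{HN2}. The main new ingredient here is the family of presentations in Lemma \ref{solvable}, together with the calculation of their homotopy types.

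\medskip
\noindent\emph{Outline of Proof of Theorem A}: In \S\ref{compare} we describe an arbitrary algebraic complex by a lattice in the rationalized second homotopy module of a fixed presentation. We show how a change of one relator affects the index of this lattice.

In \S\ref{isom} we show that, once the index is zero, the homotopy type depends only on a double coset in an adelic group. In Euler characteristic at least $2$ there is just one double coset. Together with the presentations of \S\ref{pres}, this leaves only Euler characteristic $1$.

In \S\ref{third} we treat that case by adjoining a generator, subject to a Baumslag--Solitar relation, and inserting it into an existing relator. By \S\ref{pres} the resulting group is solvable, so a calculation in the relation module shows that it is still $G$. The effect on the lattice is to multiply it by unipotent elements, which we may prescribe freely.

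In \S\ref{horo} we show that these unipotent elements meet every double coset. This comes down to the fact that a horocycle in a regular tree visits every vertex of the right parity in a finite quotient graph. Theorem C is proved afterwards, in \S\ref{count}.

\section{Comparing complexes of equal Euler characteristic}\label{compare}

Let $G$ be a finite group. Write $\Lambda=\Z[G]$, with augmentation $\epsilon$ and augmentation ideal $I$. Modules are left modules, and matrices and endomorphisms act on the right. A subscript $\ell$ denotes completion at a prime $\ell$, and $\Q J$ means $\Q\otimes J$.

An \emph{algebraic $2$--complex} $C$ is an exact sequence
\[C_2\longrightarrow C_1\stackrel{\partial_1}{\longrightarrow}C_0\longrightarrow\Z\longrightarrow0\]
with each $C_i$ finitely generated and free over $\Lambda$. Its Euler characteristic $\chi(C)$ is the alternating sum of the ranks of the $C_i$. Its \emph{invariant} is the pair $(J,k)$, where $J=\ker(C_2\to C_1)$ and $k\in\mathrm{Ext}^3_\Lambda(\Z,J)=H^3(G;J)$ is the class of the sequence. Chain maps over the identity of $\Z$ preserve $k$, and two complexes are chain homotopy equivalent exactly when their invariants are isomorphic \cite{Dyer,Johnson}. By semisimplicity,
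\begin{equation}\label{rational}
\Q J\oplus\Q\cong\Q[G]^{\chi(C)}.
\end{equation}
The free abelian group $H_2(\Z\otimes_\Lambda C)$ has rank $\chi(C)-1$ and maps onto $H_2(G)$. Thus
\begin{equation}\label{bound}
\chi(C)\ge1,\qquad\text{and}\qquad\chi(C)\ge2\ \text{ if }H_2(G)\ne0.
\end{equation}

A finite presentation $\cP$ of $G$ gives an algebraic $2$--complex $C(\cP)$, the cellular chain complex of its Cayley complex. Here $M=\ker\partial_1$ is the relation module, and $C_2\to M$ sends the basis elements to the classes $[r]$ of the relators.

Fix a positive multiple $\kappa$ of $|G|$. A subscript $(\kappa)$ means that all integers prime to $\kappa$ have been inverted. The ring $\Lambda_{(\kappa)}$ is semilocal. A \emph{modification} of $J$ is a finitely generated submodule $K\subset\Q J$ with $K_{(\kappa)}=J_{(\kappa)}$. In that case
\[H^3(G;K)=H^3(G;J_{(\kappa)})=H^3(G;J)=\bigoplus_{\ell\mid\kappa}H^3(G;J_\ell),\]
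so the pair $(K,k)$ makes sense. For any two lattices $J,K$ with $\Q J=\Q K$, define the \emph{index}
\[[J:K]=[J/(J\cap K)]-[K/(J\cap K)].\]
It lies in the Grothendieck group of finite $\Lambda$--modules, which is free abelian on the simple modules, and it satisfies $[J:K]+[K:K']=[J:K']$.

\begin{lemma}\label{index}
Let $C,C'$ have invariants $(J,k),(J',k')$. Suppose that they agree in degrees $0$ and $1$, and are given in degree $2$ by surjections $\varphi,\varphi'\colon\Lambda^s\to M=\ker\partial_1$. Let $\alpha\in\GL_s(\Lambda_{(\kappa)})$ satisfy $\alpha\varphi=\varphi'$. Then $J'\alpha$ is a modification of $J$, and
\[(J',k')\cong(J'\alpha,k),\qquad[J:J'\alpha]=[\Lambda^s:\Lambda^s\alpha].\]
\end{lemma}

\begin{proof}
The matrix $\alpha$ defines an isomorphism $C'_{(\kappa)}\to C_{(\kappa)}$ which is the identity in degrees $0$ and $1$. This proves everything except the formula for the index. Both $\Lambda^s$ and $\Lambda^s\alpha$ are mapped onto $M$ by $\varphi$, with kernels $J$ and $J'\alpha$. Choose an integer $c>0$ with $c\Lambda^s\alpha\subset\Lambda^s$. The snake lemma gives
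\begin{align*}
[\Lambda^s:c\Lambda^s\alpha]&=[J:cJ'\alpha]+[M:cM],\\
[\Lambda^s\alpha:c\Lambda^s\alpha]&=[J'\alpha:cJ'\alpha]+[M:cM],
\end{align*}
and we subtract.
\end{proof}

The function $\alpha\mapsto[\Lambda^s:\Lambda^s\alpha]$ is a homomorphism to an abelian group, and is compatible with increasing $s$. Elementary matrices are commutators when $s\ge3$, so it vanishes on them.

\begin{lemma}\label{principal}
Let $C,C'$ have invariants $(J,k),(J',k')$, and let $\chi(C)=\chi(C')$. There are a modification $K$ of $J$ and a unit $\tau\in\Lambda_{(\kappa)}$ with
\[(J',k')\cong(K,k),\qquad[J:K]=[\Lambda:\Lambda\tau].\]
\end{lemma}

\begin{proof}
Two surjections from free modules onto the same module become isomorphic when each is extended by zero over the domain of the other. Apply this first to the maps onto $\Z$, and then to the maps $\partial_1$. We find that after adding identity maps of free modules, in degrees $1,0$ and then in degrees $2,1$, the complexes agree in degrees $0$ and $1$. Their invariants are unchanged. As their Euler characteristics are equal, they are now given by surjections $\varphi,\varphi'\colon\Lambda^s\to M$ with the same $s$.

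Choose matrices with $\beta\varphi=\varphi'$ and $\gamma\varphi'=\varphi$. Then $(1-\gamma\beta)\varphi=0$, and the left ideal generated by $\beta$ and $1-\gamma\beta$ contains $1$. The semilocal ring $M_s(\Lambda_{(\kappa)})$ has stable range one \cite{Bass}, so it contains an element $\delta$ such that $\alpha=\beta+\delta(1-\gamma\beta)$ is invertible. We have $\alpha\varphi=\varphi'$. Again by semilocality, $\alpha$ is a product of elementary matrices and a matrix $\mathrm{diag}(1,\dots,1,\tau)$. Take $K=J'\alpha$ and apply Lemma \ref{index}.
\end{proof}

\begin{definition}
A complex $C'$ is \emph{close to} a complex with invariant $(J,k)$ if the invariant of $C'$ is isomorphic to $(K,k)$, for a modification $K$ of $J$ with $[J:K]=0$.
\end{definition}

Now single out one relator in a presentation $\cP=\langle X\mid R,r\rangle$ of $G$. Let $N$ be the kernel of $\langle X\mid R\rangle\to G$. Then $N^\ab$ is the quotient of the relation module $M$ by the classes of the relators in $R$, and it is generated over $\Lambda$ by $[r]$.

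\begin{lemma}\label{change}
Let $C=C(\cP)$, and let $C'$ and $\tau$ be as in Lemma \ref{principal}. Suppose that a word $r'$ normally generates $N$ in $\langle X\mid R\rangle$, and that $[r']=\tau[r]$ in $N^\ab_{(\kappa)}$. Then $C'$ is close to $C(\cP')$, where $\cP'=\langle X\mid R,r'\rangle$.
\end{lemma}

\begin{proof}
In $M_{(\kappa)}$, the difference $[r']-\tau[r]$ is a linear combination of the classes of the relators in $R$. So Lemma \ref{index} applies to $C(\cP)$ and $C(\cP')$, with a triangular matrix $\alpha$ whose diagonal is $(1,\dots,1,\tau)$. If $(J'',k'')$ is the invariant of $C(\cP')$, then $[J:J''\alpha]=[\Lambda:\Lambda\tau]=[J:K]$. Hence $K\alpha^{-1}$ is a modification of $J''$ of index zero, and $(K\alpha^{-1},k'')\cong(K,k)$.
\end{proof}

\section{Isomorphisms between lattices}\label{isom}

In this section we examine when close complexes are equivalent.

For a finite dimensional semisimple $\Q$--algebra $A$, let $A^1$ be the group of elements of reduced norm $1$. Let $\widehat A^1$ be the corresponding group of finite adeles, that is, the restricted product of the groups $(\Q_\ell\otimes A)^1$. It contains $A^1$ diagonally. We use the strong approximation theorem of Eichler and Kneser in the following form.

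\begin{theorem}[{\cite[Theorem 7.12]{PR}}]\label{strong}
Let $A$ be simple. If $A$ is not a totally definite quaternion algebra, then $A^1$ is dense in $\widehat A^1$. If it is one, and it splits at a prime $\mathfrak l$ of its centre, then $A^1_{\mathfrak l}A^1$ is dense in $\widehat A^1$.
\end{theorem}

Let $(J,k)$ be the invariant of a complex $C$, and put $E=\mathrm{End}_{\Q[G]}(\Q J)$. For $g\in\widehat E^1$, let $Jg\subset\Q J$ be the lattice with completions $J_\ell g_\ell$. Say that $g$ is \emph{trivial at $\kappa$} if $g_\ell=1$ for all $\ell\mid\kappa$. Then $Jg$ is a modification of $J$. Define a compact open subgroup
\begin{equation}\label{W}
W=\{g\in\widehat E^1: J_\ell g_\ell=J_\ell\text{ and }J_\ell(g_\ell-1)\subset\kappa J_\ell\text{ for all }\ell\}.
\end{equation}

\begin{lemma}\label{coset}
Every modification $K$ of $J$ with $[J:K]=0$ has the form $Jg$, with $g\in\widehat E^1$ trivial at $\kappa$. If $g,g'$ are trivial at $\kappa$ and $g\in Wg'E^1$, then $(Jg,k)\cong(Jg',k)$.
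\end{lemma}

\begin{proof}
Put $g_\ell=1$ whenever $K_\ell=J_\ell$. Each of the finitely many other primes $\ell$ is prime to $|G|$, so $\Lambda_\ell$ is a product of matrix rings over commutative discrete valuation rings. In each factor, Morita equivalence turns $J_\ell$ and $K_\ell$ into two lattices in a vector space. Take a linear map carrying the first onto the second. The valuation of its determinant is the coefficient in $[J:K]$ of the simple module belonging to this factor. That coefficient is zero, so after composing with an automorphism of the first lattice we may assume that the determinant is $1$. These maps define $g_\ell$.

Now let $g=vg'\gamma$, with $v\in W$ and $\gamma\in E^1$. Then $\gamma$ maps $Jg'$ isomorphically onto $Jg$. For $\ell\mid\kappa$ we have $\gamma=v_\ell^{-1}$, so $\gamma-1$ is $\kappa$ times an endomorphism of $J_\ell$. Thus $\gamma$ acts trivially on $H^3(G;J_\ell)$, and so preserves $k$.
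\end{proof}

\begin{lemma}\label{two}
If $\chi(C)\ge2$ and $C'$ is close to $C$, then $C'\simeq C$.
\end{lemma}

\begin{proof}
Let $\chi=\chi(C)$. By (\ref{rational}), the simple factors of $E$ are $M_{\chi-1}(\Q)$ and the algebras $M_\chi(A)$, with $A$ a nontrivial simple factor of $\Q[G]$. None is a totally definite quaternion algebra. So $\widehat E^1=WE^1$ by Theorem \ref{strong}, and we apply Lemma \ref{coset} with $g'=1$.
\end{proof}

This already gives a realization result.

\begin{lemma}\label{finite}
Let $\cP=\langle X\mid R,r\rangle$ present $G$, and suppose that $\Gamma=\langle X\mid R\rangle$ is finite. Every algebraic $2$--complex $C'$ with $\chi(C')=\chi(C(\cP))$ is equivalent to the complex of $\langle X\mid R,r'\rangle$, for some normal generator $r'$ of $N=\ker(\Gamma\to G)$. Any word representing this element of $\Gamma$ may be used.
\end{lemma}

\begin{proof}
As $\Gamma$ is finite we have $|R|\ge|X|$, so $\chi(C')\ge2$. Take $\kappa=|\Gamma|$, and take $\tau$ from Lemma \ref{principal}. We have $N^\ab_{(\kappa)}=N^\ab$, and $\Lambda_{(\kappa)}$ acts on this module through $\Lambda/\kappa\Lambda$. So $\tau[r]$ generates $N^\ab$ over $\Lambda$. By Lemmas \ref{change} and \ref{two}, it suffices to lift this generator to a normal generator of $N$.

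We use the counting argument of Gasch\"utz \cite{Gaschutz}. Consider the normal subgroups $H$ of $\Gamma$ which lie in $N$ and map onto $N^\ab$. For a module generator $z$ of $N^\ab$, let $c(H,z)$ be the number of lifts of $z$ to $N$ whose normal closure in $\Gamma$ is $H$. The normal closure of any lift is one of the subgroups considered, so
\[\sum_{H'\subset H}c(H',z)=|H\cap[N,N]|.\]
By induction on $|H|$, the number $c(H,z)$ does not depend on $z$. Hence $c(N,\tau[r])=c(N,[r])>0$.
\end{proof}

The case $N=1$ is the following known fact (compare \cite{Browning,Hambleton}).

\begin{lemma}\label{higher}
Let $\cP$ present $G$. Every algebraic $2$--complex $C'$ with $\chi(C')>\chi(C(\cP))$ is equivalent to the complex of $\cP$ with trivial relators appended.
\end{lemma}

\begin{proof}
Append trivial relators until the Euler characteristics agree, and apply Lemma \ref{finite} with $r$ the last of them.
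\end{proof}

\section{Presentations of solvable groups}\label{pres}

Suppose that some words generate the relation module of $G$. The group which they define then maps onto $G$ with perfect kernel. If that group is solvable, the kernel is trivial. In this section we give two families of presentations for which solvability is automatic.

Fix coprime integers $0<p<q$, and let
\[r_0=yx^py^{-1}x^{-q},\qquad B=\langle x,y\mid r_0\rangle.\]
Let $r$ be a word in $x,y$ whose exponent sum in $y$ is $n\ne0$. There are distinct positive multiples $f,f'$ of $q$ such that
\begin{equation}\label{commensurate}
rx^fr^{-1}=x^{f'}\quad\text{in }B.
\end{equation}
Indeed, if $r$ has length $t$, we may take $f=(pq)^{t+1}$ and $f'=f(q/p)^n$.

\begin{lemma}\label{normalize}
In any group, suppose that $gz^\mu g^{-1}=z^\nu$, where $\mu,\nu$ are coprime and $z$ has finite order $o$. Then $o$ is prime to $\mu\nu$, and $g$ normalizes $\langle z\rangle$.
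\end{lemma}

\begin{proof}
The conjugate elements $z^\mu,z^\nu$ have equal order, so $\gcd(o,\mu)=\gcd(o,\nu)$. Both numbers must be $1$, so both elements generate $\langle z\rangle$.
\end{proof}

The next argument is the one used by Miller and Schupp \cite{MS} for presentations of the trivial group.

\begin{lemma}\label{MS}
The group $B/\ncl r$ is finite, and $\langle x\rangle$ is a normal subgroup of it with cyclic quotient of order $|n|$.
\end{lemma}

\begin{proof}
By (\ref{commensurate}) we have $x^{f-f'}=1$ in this group, so $\langle x\rangle$ is normal by Lemma \ref{normalize}. Setting $x=1$ leaves $\langle y\mid y^n\rangle$.
\end{proof}

The following presentations are due to Wamsley \cite{Wamsley} and Beyl \cite{Beyl}. We include a proof of the form we need.

\begin{lemma}\label{cover}
Let $G$ be a finite metacyclic group. For suitable coprime $0<p<q$ and positive $n,t$, the finite group $\Gamma=\langle x,y\mid r_0,\ y^nx^{-t}\rangle$ maps onto $G$. The kernel is cyclic, central, contained in $[\Gamma,\Gamma]$ and isomorphic to $H_2(G)$.
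\end{lemma}

\begin{proof}
Let $x$ generate a normal subgroup of $G$ of order $m$, and let $y$ generate $G$ modulo this subgroup. Let $n$ be its index. Changing the generator $x$ if necessary, we have $y^n=x^t$ with $t$ a positive divisor of $m$. Write $yxy^{-1}=x^\rho$ and $d=\gcd(m,\rho-1)$. Choose $p>0$ prime to $m$ with $p(\rho-1)\equiv d\pmod m$, and put $q=p+d$. Then $p,q$ are coprime and $r_0=1$ in $G$. So $\Gamma$ maps onto $G$.

By Lemma \ref{MS}, $\Gamma$ is finite and $\langle x\rangle$ has index $n$ in it. The kernel is therefore $\langle x^m\rangle$. It is central, because $x^t=y^n$ is central and $t\mid m$. It lies in $[\Gamma,\Gamma]$, because $x^d$ does and $d\mid m$. Finally $H_2(\Gamma)=0$ by (\ref{bound}), so the five term exact sequence in homology identifies $H_2(G)$ with the kernel.
\end{proof}

We now come to the family on which the proof of Theorem A rests. The integers $u$ and $j$ in it are free parameters.

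\begin{lemma}\label{solvable}
Let $r,f,f'$ be as in (\ref{commensurate}). Let $u\ge1$ and $j$ be integers, and put $i=u^{f+f'+q}$. Then the group
\[H=\langle x,y,a\mid yx^py^{-1}=x^q,\quad r=a^i\,ya^{ij}y^{-1},\quad xa^ux^{-1}=a^{u+1}\rangle\]
is solvable.
\end{lemma}

\begin{proof}
Put $b=ya^jy^{-1}$, so that $r=a^ib^i$, and let $s$ be the rational number $(u+1)/u$. For integers $t\geq0$ and $v$ we have
\begin{equation}\label{conj}
\begin{aligned}
x^ta^vx^{-t}&=a^{vs^t}&&\text{if }u^t\mid v,\\
x^{qt}b^vx^{-qt}&=b^{vs^{pt}}&&\text{if }u^{pt}\mid v.
\end{aligned}
\end{equation}
The first formula follows by induction on $t$. The second follows from the first, as $x^{qt}=yx^{pt}y^{-1}$.

We first show that $a$ has finite order. Substituting $r=a^ib^i$ in (\ref{commensurate}) gives $b^ix^fb^{-i}=a^{-i}x^{f'}a^i$. By (\ref{conj}) this reads $b^{-\beta}x^f=a^\alpha x^{f'}$, where
\[\alpha=i(s^{f'}-1),\qquad\beta=i(s^{pf/q}-1).\]
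By the choice of $i$, these are positive integers divisible by $u^q$. The element $b^\beta a^\alpha=x^{f-f'}$ commutes with $x^q$, so $b^{\beta s^p}a^{\alpha s^q}=b^\beta a^\alpha$. Hence
\[z:=a^{\alpha(s^q-1)}=b^{\beta(1-s^p)}.\]
Conjugate $z^{u^q}$ by $x^q$. Regarding $z$ first as a power of $a$ and then as a power of $b$, we obtain $z^{u^qs^q}=z^{u^qs^p}$. The two exponents differ, so $z$ has finite order. As $\alpha(s^q-1)\ne0$, so does $a$.

By Lemma \ref{normalize}, the order of $a$ is prime to $u$, and $x$ normalizes $\langle a\rangle$. Choose $t>0$ such that $x^t$ commutes with $a$. Then $x^{qt}=yx^{pt}y^{-1}$ commutes with both $a$ and $b$, and hence with $r$. Now (\ref{commensurate}) gives $x^{qt(f-f')}=1$. By Lemma \ref{normalize} again, $y$ normalizes $\langle x\rangle$. So does $r$, being a word in $x$ and $y$.

The subgroup $H_0=\langle a,x\rangle$ is finite and metacyclic, and $yH_0y^{-1}$ contains $b$ and $x$. Since $a^{-i}=b^ir^{-1}$, we have
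\[a^{-i}\langle x\rangle a^i=b^i\langle x\rangle b^{-i}\subset yH_0y^{-1}.\]
Thus $yH_0y^{-1}$ contains $a^{-i}xa^ix^{-1}=a^{i/u}$. This element generates $\langle a\rangle$, because $i/u$ is a power of $u$. So $H_0\subset yH_0y^{-1}$, and equality holds by finiteness. Therefore $H_0$ is normal in $H$, with cyclic quotient.
\end{proof}

\section{Adjoining a third generator}\label{third}

In this section $G$ is a finite metacyclic group with $H_2(G)=0$. By Lemma \ref{cover} it has a presentation
\begin{equation}\label{balanced}
\cP=\langle x,y\mid r_0,r\rangle.
\end{equation}
We fix the surjection $B\to G$ and its kernel $N$, but allow $r$ to be any normal generator of $N$. Its exponent sum in $y$ is nonzero, since $G$ is finite. Let $m$ be the order of $x$ in $G$, and let $L\subset\Lambda$ be the annihilator of $[r]\in N^\ab$.

\begin{lemma}\label{ideal}
Taking the coefficient of $r$ identifies the module $J$ of $C(\cP)$ with $L$. Moreover $L\subset I$, and $I/L$ is the torsion subgroup of $N^\ab\cong\Lambda/L$.
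\end{lemma}

\begin{proof}
The coefficient map takes $J$ onto $L$. For injectivity, suppose that $\lambda[r_0]=0$ in the relation module. The two Fox derivatives of $r_0$ give
\[\lambda(1-x^q)=0,\qquad\lambda y(1+x+\dots+x^{p-1})=\lambda(1+x+\dots+x^{q-1}).\]
As $x^q$ generates the normal subgroup $\langle x\rangle$, the first equation gives $\lambda x=\lambda$ and $\lambda yx=\lambda y$. The second then becomes $p\lambda y=q\lambda$. So $p^{|G|}\lambda=q^{|G|}\lambda$, and $\lambda=0$.

By (\ref{rational}) we have $\Q L\cong\Q I$, which has no trivial quotient. Hence $L$ is contained in $I$, with finite index.
\end{proof}

From now on take $\kappa=|G|\cdot|I/L|$. By Lemma \ref{ideal}, this does not depend on $r$. Note that $L_\ell=I_\ell$ for $\ell\nmid\kappa$.

\begin{lemma}\label{close}
Every algebraic $2$--complex $C'$ with $\chi(C')=1$ is close to the complex of some presentation of the form (\ref{balanced}).
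\end{lemma}

\begin{proof}
Start with any such $\cP$, and take $K$ and $\tau$ from Lemma \ref{principal}. Let $\ell\nmid\kappa$. The trivial module $\Z/\ell$ has coefficient zero in $[J:K]$, since $\Sigma$ annihilates $\Q J$. Its coefficient in $[\Lambda:\Lambda\tau]$ is the $\ell$--adic valuation of $\epsilon(\tau)$. So $\epsilon(\tau)$ is a unit at every prime, and after changing the sign of $\tau$ we may assume that $\epsilon(\tau)=1$.

As $(I/L)_{(\kappa)}=I/L$, there is $\lambda\in1+I$ with $\lambda\equiv\tau$ modulo $L_{(\kappa)}$. The module $\Lambda/(L+\Lambda\lambda)$ is a quotient of $I/L$, so it is annihilated by $\kappa$. It vanishes on localizing, so it is zero. Thus $\lambda[r]$ generates $N^\ab$.

Let $r'$ be a word representing an element of $N$ with class $\lambda[r]$. Since $\epsilon(\lambda)=1$, it has the same exponent sum in $y$ as $r$. The kernel of $B/\ncl{r'}\to G$ is perfect, and it is solvable by Lemma \ref{MS}. So $r'$ normally generates $N$, and Lemma \ref{change} applies.
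\end{proof}

Now fix $\cP$, with invariant $(L,k)$. The algebra $E$ of \S\ref{isom} is the product of the nontrivial simple factors of $\Q[G]$, acting on $\Q L=\Q I$ by right multiplication. We next define some unipotent elements of $\widehat E^1$.

Let $\ell\nmid\kappa$ be a prime with $\ell\equiv1\pmod{|G|}$. The $m$th roots of unity lie in $\Z_\ell$ and are distinct modulo $\ell$. Each such root $\omega$ gives an idempotent
\[e_\omega=\frac1m\sum_{t=0}^{m-1}\omega^{-t}x^t\in\Lambda_\ell.\]
These idempotents are orthogonal, have sum $1$, and are permuted by conjugation by $y$. Write $ye_\omega y^{-1}=e_{\omega'}$, and call $(\ell,\omega)$ \emph{admissible} if $\omega'\ne\omega$. In that case $\omega\ne1$, and $\eta=ye_\omega=e_{\omega'}y$ satisfies
\begin{equation}\label{eta}
\eta^2=0,\qquad\eta x=\omega\eta,\qquad x\eta=\omega'\eta.
\end{equation}
For $\xi\in\Q_\ell$, let $U_{\ell,\omega}(\xi)\in\widehat E^1$ be the element which is $1+\xi\eta$ at $\ell$ and is $1$ at all other primes.

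\begin{lemma}\label{unipotent}
Let $g$ be a finite product of elements $U_{\ell,\omega}(\xi)$, in which the pairs $(\ell,\omega)$ are admissible and the primes $\ell$ are distinct. Then $(Lg,k)$ is isomorphic to the invariant of a presentation of $G$ with three generators and three relators.
\end{lemma}

\begin{proof}
Call the primes occurring in the product \emph{marked}. Each comes with its own $\omega,\omega',\eta$ and $\xi$. At a marked prime $\omega-1$ is a unit. So by the Chinese remainder theorem there is a positive multiple $u$ of $\kappa$ such that, at every marked prime, $\delta=1+u-u\omega$ satisfies
\[\delta\in\ell\Z_\ell,\qquad\xi\delta\in\Z_\ell.\]
Put
\[\theta=1+u-ux\in\Lambda,\qquad D=(u+1)^m-u^m.\]
The positive integer $D$ is prime to $u$, and $\theta$ divides $D$ in $\Z[\langle x\rangle]$. In particular $\theta$ is invertible in $\Q[G]$, and $D$ annihilates $T=\Lambda/\Lambda\theta$.

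At a marked prime, $\delta$ divides $D$ in $\Z_\ell$. So $\delta\neq0$ and $\ell\mid D$, and both $u$ and
\[\delta'=1+u-u\omega'=\delta+u(\omega-\omega')\]
are units of $\Z_\ell$. Choose an integer $j$ such that
\[j\equiv-\xi\delta/\delta'\pmod{D\Z_\ell}\]
at each marked prime, and $j\in D\Z_\ell$ at every other prime $\ell$ dividing $D$.

Let $\cQ$ be the presentation of Lemma \ref{solvable} with these values of $u$ and $j$. Map its group $H$ onto $G$ by sending $a$ to $1$. The relation module of $G$ on the generators $x,y,a$ is $M\oplus\Lambda$, where $M$ is the relation module on $x,y$ and the second summand is generated by $[a]$. Up to sign, the relators of $\cQ$ have classes
\begin{equation}\label{classes}
([r_0],\,0),\qquad([r],\,-i(1+jy)),\qquad(0,\,\theta).
\end{equation}
Define
\[\psi\colon L\to T,\qquad\lambda\mapsto\lambda\, i(1+jy)+\Lambda\theta,\]
and let $L'=\ker\psi$. If $\psi$ is onto, the elements (\ref{classes}) generate $M\oplus\Lambda$. By Lemma \ref{ideal} and the invertibility of $\theta$ in $\Q[G]$, taking the second coefficient identifies the module of linear relations among these elements with $L'$.

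We claim that $\psi$ is onto and that $L'\theta^{-1}=Lg$. We check this at each prime $\ell$. Since $\epsilon(\theta)=1$, we always have
\begin{equation}\label{meet}
I_\ell+\Lambda_\ell\theta=\Lambda_\ell,\qquad I_\ell\cap\Lambda_\ell\theta=I_\ell\theta.
\end{equation}
Also, as $\kappa$ divides $u$,
\begin{equation}\label{congruence}
L(\theta-1)\subset\kappa I\subset|G|\,L.
\end{equation}

Suppose first that $\ell\nmid D$, which includes all $\ell\mid\kappa$. Then $\theta$ is a unit of $\Lambda_\ell$, so $T_\ell=0$ and $L'_\ell=L_\ell$. By (\ref{congruence}) we have $L_\ell\theta\subset L_\ell$. These two lattices have the same finite index in $I_\ell=I_\ell\theta$, so they are equal. Thus $L'_\ell\theta^{-1}=L_\ell$.

Suppose next that $\ell\mid D$ and $\ell$ is not marked. Then $L_\ell=I_\ell$, the integer $i$ is a unit, and $j$ annihilates $T_\ell$. So $\psi_\ell$ is a unit multiple of the natural map $I_\ell\to T_\ell$. By (\ref{meet}) it is onto, and $L'_\ell\theta^{-1}=I_\ell=L_\ell$.

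Finally let $\ell$ be marked. Again $L_\ell=I_\ell$ and $i$ is a unit. For each root $\zeta\ne\omega$, the element $e_\zeta\theta=(\delta+u(\omega-\zeta))e_\zeta$ is a unit multiple of $e_\zeta$. Hence $1-e_\omega\in\Lambda_\ell\theta$, and so
\[\lambda(1+jy)\equiv\lambda(1+j\eta)\pmod{\Lambda_\ell\theta}\qquad(\lambda\in\Lambda_\ell).\]
Right multiplication by $1+j\eta$ is an automorphism of $I_\ell$, with inverse $1-j\eta$. By (\ref{meet}), $\psi_\ell$ is onto and $L'_\ell=I_\ell\theta(1-j\eta)$. From (\ref{eta}) we get $\theta\eta\theta^{-1}=(\delta'/\delta)\eta$. Since $-j\delta'/\delta\equiv\xi$ modulo $\Z_\ell$, we conclude that
\[L'_\ell\theta^{-1}=I_\ell\bigl(1-j(\delta'/\delta)\eta\bigr)=I_\ell(1+\xi\eta).\]
This proves the claim.

As $\psi$ is onto, the kernel of $H\to G$ is perfect. It is therefore trivial by Lemma \ref{solvable}, and $\cQ$ presents $G$. Killing the basis elements belonging to $a$ and to the third relator gives a chain map $C(\cQ)\to C(\cP)$ over the identity of $\Z$. It induces the inclusion $L'\subset L$. So $C(\cQ)$ has invariant $(L',k)$. By (\ref{congruence}), $\theta$ acts trivially on $H^3(G;L_\ell)$ for each $\ell\mid\kappa$. Hence right multiplication by $\theta^{-1}$ is an isomorphism $(L',k)\cong(Lg,k)$.
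\end{proof}

\section{Reaching every class along a horocycle}\label{horo}

We must now show that the elements $g$ of Lemma \ref{unipotent} meet every double coset in $W\backslash\widehat E^1/E^1$. Only the totally definite quaternion factors of $E$ present a difficulty. As in Kneser's method of neighbouring lattices, we study each of them through the tree attached to one split prime.

The first lemma is a combinatorial analogue of Hedlund's theorem that horocycles on a compact hyperbolic surface are dense \cite{Hedlund}. It follows from the familiar mixing property of non-backtracking walks, for which we give a direct argument.

\begin{lemma}\label{tree}
Let a group $\Delta$ act freely on the regular tree of valency $\ell+1\ge3$, preserving its two colour classes and with finite quotient. Let $v_0,v_1,\dots$ be a ray. For all large $t$, each vertex of the same colour as $v_0$ is $\Delta$--equivalent to a vertex $v$ with
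\begin{equation}\label{horocycle}
\mathrm{dist}(v,v_t)=t,\qquad\mathrm{dist}(v,v_{t+1})=t+1.
\end{equation}
\end{lemma}

\begin{proof}
The quotient is a finite connected bipartite graph of valency $\ell+1$, possibly with multiple edges. A \emph{successor} of a directed edge is a directed edge, other than its reverse, which starts where it ends. Every directed edge has $\ell$ successors and $\ell$ predecessors. Let $S_0$ consist of one directed edge, and let $S_{t+1}$ be the set of successors of members of $S_t$. Let $V_t$ be the set of endpoints of members of $S_t$. It is nonempty and lies in one colour class.

Counting pairs of consecutive edges gives $|S_{t+1}|\ge|S_t|$. Equality holds only if $S_t$ contains every predecessor of every member of $S_{t+1}$. As the valency is at least $3$, two edges with the same endpoint have a common successor. So equality implies that $S_t$ consists of all edges ending in $V_t$.

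The graph is finite, so equality holds for all large $t$. For such $t$, the set $S_{t+1}$ is both the set of all edges starting in $V_t$ and the set of all edges ending in $V_{t+1}$. Hence $V_t\cup V_{t+1}$ is closed under adjacency, and $V_t$ is a whole colour class.

There are finitely many choices for $S_0$, so any large $t$ serves for all of them at once. Fix such a $t$, and take for $S_0$ the image of the edge from $v_{t+1}$ to $v_t$. Then $V_t$ is the image of the set of vertices satisfying (\ref{horocycle}), and this set contains $v_0$.
\end{proof}

\begin{lemma}\label{quaternion}
Let $A$ be a totally definite quaternion algebra, and let $\mathfrak l$ be a prime of its centre with $A_{\mathfrak l}=M_2(\Q_\ell)$. Let $V$ be an open subgroup of $\widehat A^1$ containing $\SL_2(\Z_\ell)\subset A^1_{\mathfrak l}$, and let $U\subset A^1_{\mathfrak l}$ be the group of matrices
\[U(\xi)=\begin{pmatrix}1&0\\ \xi&1\end{pmatrix},\qquad\xi\in\Q_\ell.\]
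Then $\widehat A^1=VUA^1$.
\end{lemma}

\begin{proof}
We may shrink $V$ to $\SL_2(\Z_\ell)\times V'$, where $V'$ is a compact open subgroup of the adeles away from $\mathfrak l$. Let $\Delta$ be the group of elements of $A^1$ which lie in $V'$ away from $\mathfrak l$. By imposing a congruence condition at another prime, we may assume that $\Delta$ is torsion free. Since $A$ is totally definite, $\Delta$ is a discrete cocompact subgroup of $\SL_2(\Q_\ell)$ \cite[Chapter IV, \S1]{Vigneras}.

Consider the tree of homothety classes of lattices in the space of row vectors $\Q_\ell^2$ \cite[Chapter II]{Serre}. The group $\SL_2(\Q_\ell)$ acts on it with compact open vertex stabilizers, preserving the colour classes. So $\Delta$ satisfies the hypotheses of Lemma \ref{tree}. Let $v_t$ be the class of $\Z_\ell\oplus\ell^t\Z_\ell$. For $\xi\in\ell^{-t}\Z_\ell$ the matrix $U(\xi)$ fixes $v_t$ and $v_{t+1}$, so $v_0U(\xi)$ satisfies (\ref{horocycle}). This gives $\ell^t$ distinct vertices, which are all the solutions of (\ref{horocycle}). The stabilizer of $v_0$ is $\SL_2(\Z_\ell)$. Hence Lemma \ref{tree} gives
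\[A^1_{\mathfrak l}=\SL_2(\Z_\ell)\,U\,\Delta_{\mathfrak l},\]
where $\Delta_{\mathfrak l}$ is the image of $\Delta$ in $A^1_{\mathfrak l}$. Inside $\widehat A^1$ we have $\Delta_{\mathfrak l}\subset V'\Delta$, and $V'$ commutes with $U$. So $A^1_{\mathfrak l}\subset VUA^1$. Finally $\widehat A^1=VA^1_{\mathfrak l}A^1$ by Theorem \ref{strong}.
\end{proof}

\begin{lemma}\label{reach}
Let $G$ and $\cP$ be as in \S\ref{third}. Every complex close to $C(\cP)$ is equivalent to the complex of a presentation of $G$ with three generators.
\end{lemma}

\begin{proof}
By Lemma \ref{coset}, the complex has invariant $(Lg,k)$ with $g\in\widehat E^1$ trivial at $\kappa$. By Lemmas \ref{coset} and \ref{unipotent}, it is enough to find a product $g'$ as in Lemma \ref{unipotent} with $g\in Wg'E^1$.

Let $A_1,\dots,A_s$ be those simple factors of $E$ which are totally definite quaternion algebras; there may be none. Let $\ell\nmid\kappa$ be a prime with $\ell\equiv1\pmod{|G|}$. Then $\Q_\ell$ is a splitting field for $G$. So each simple factor of $\Q_\ell\otimes(A_1\times\dots\times A_s)$ is given by an absolutely irreducible representation $\sigma\colon G\to\GL_2(\Q_\ell)$.

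The reduced norm of a group element in $A_\nu$ is a totally positive root of unity, so $\det\sigma=1$. The matrix $\sigma(x)$ is not scalar, since $\sigma(G)$ is not abelian. It therefore has two distinct eigenvalues. The matrix $\sigma(y)$ normalizes $\langle\sigma(x)\rangle$, so it permutes the two eigenlines, and by irreducibility it exchanges them. If $v$ is an eigenvector of $\sigma(x)$, with eigenvalue $\omega$, then in the basis $v,\sigma(y)v$ we have
\[\sigma(x)=\begin{pmatrix}\omega&0\\0&\omega^{-1}\end{pmatrix},\qquad
\sigma(y)=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
\sigma(ye_\omega)=\begin{pmatrix}0&0\\1&0\end{pmatrix}.\]
Three things follow. First, $(\ell,\omega)$ is admissible, and $U_{\ell,\omega}(\xi)$ has component $U(\xi)$ in the factor belonging to $\sigma$. Second, $\sigma$ is determined up to equivalence by either eigenvalue of $\sigma(x)$. So $e_\omega$ vanishes in every other simple factor of $\Q_\ell\otimes(A_1\times\dots\times A_s)$, and $U_{\ell,\omega}(\xi)$ is trivial there. Third, $\sigma(\Lambda_\ell)=M_2(\Z_\ell)$. This ring is a direct factor of $\Lambda_\ell$, and $L_\ell=I_\ell$, so $W$ contains the corresponding group $\SL_2(\Z_\ell)$.

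By Dirichlet's theorem we can choose distinct primes $\ell_1,\dots,\ell_s$ of this kind. For each $\nu$ choose a simple factor of $\Q_{\ell_\nu}\otimes A_\nu$, with eigenvalue $\omega_\nu$. By Lemma \ref{quaternion} there is $\xi_\nu$ such that the component of $g$ in $\widehat A_\nu^1$ lies in $(W\cap\widehat A_\nu^1)\,U(\xi_\nu)\,A_\nu^1$. Put
\[g'=\prod_{\nu=1}^sU_{\ell_\nu,\omega_\nu}(\xi_\nu).\]
Its component in $\widehat A^1_\nu$ is exactly $U(\xi_\nu)$. If $A$ is any other simple factor of $E$, then $A^1$ is dense in $\widehat A^1$. So $(W\cap\widehat A^1)\,g'_A\,A^1=\widehat A^1$, whatever the component $g'_A$ may be. Taking the product over all simple factors gives $g\in Wg'E^1$.
\end{proof}

\begin{thmA}
Every algebraic $2$--complex over a finite metacyclic group $G$ is chain homotopy equivalent to the complex of a presentation of $G$ with at most three generators.
\end{thmA}

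\begin{proof}
Let $C$ be such a complex, and take $\Gamma$ from Lemma \ref{cover}.

Suppose that $H_2(G)\ne0$. Then $\chi(C)\ge2$ by (\ref{bound}). Adding one relator to the presentation of $\Gamma$ gives a two--generator presentation of $G$ of Euler characteristic $2$. Lemma \ref{finite} applies if $\chi(C)=2$, and Lemma \ref{higher} applies if $\chi(C)>2$.

Suppose that $H_2(G)=0$. Then $G=\Gamma$ has a two--generator presentation of Euler characteristic $1$, and Lemma \ref{higher} applies if $\chi(C)>1$. Otherwise $\chi(C)=1$, and the result follows from Lemmas \ref{close} and \ref{reach}.
\end{proof}

\begin{thmB}
Every finite metacyclic group has the D(2) property. In particular $Q_{4n}$ has it for every $n$.
\end{thmB}

\begin{proof}
Combine Theorem A with Theorem \ref{realization}. The group $Q_{4n}$ is metacyclic, since it has a cyclic subgroup of index $2$.
\end{proof}

\section{Counting the minimal modules}\label{count}

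It remains to prove Theorem C. Recall that $\Omega_3(\Z)$ is the set of isomorphism classes of modules stably isomorphic to the module $J$ of an algebraic $2$--complex. Its levels are given by $\Z$--rank. The following standard fact is proved as in \cite[\S2]{MO}.

\begin{lemma}\label{occurs}
Every $K\in\Omega_3(\Z)$ is the module of an algebraic $2$--complex $C'$, and has $\Z$--rank $\chi(C')|G|-1$.
\end{lemma}

\begin{proof}
Write $K\oplus\Lambda^s\cong J\oplus\Lambda^t\subset C_2\oplus\Lambda^t$, where $J$ is the module of $C$. The quotient $P=(C_2\oplus\Lambda^t)/\Lambda^s$ is torsion free, so $\mathrm{Ext}^1_\Lambda(P,\Lambda)=0$ and $P$ is stably free. The map $P\to C_1$ has kernel $K$ and the same image as $C_2$. Adding the identity map of a suitable free module in degrees $2,1$ gives $C'$. The rank is given by (\ref{rational}).
\end{proof}

We also need the classical description of the possible $k$--invariants on a given module.

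\begin{theorem}[\cite{Swan,Dyer}]\label{swan}
Let $(J,k)$ be the invariant of an algebraic $2$--complex. Then $H^3(G;J)$ is cyclic of order $|G|$, generated by $k$. For $d$ prime to $|G|$, the pair $(J,dk)$ is the invariant of an algebraic $2$--complex if and only if $(d,\Sigma)$ is stably free. Such $d$ form a subgroup of $(\Z/|G|)^\times$ containing $-1$.
\end{theorem}

\begin{proof}[Proof of Theorem C]
The presentation $\langle X\mid R,w\rangle$ has Euler characteristic $2$, which is least possible by (\ref{bound}). By Lemmas \ref{finite} and \ref{higher}, every algebraic $2$--complex over $G$ comes from a presentation. So $G$ has the D(2) property, by Theorem \ref{realization}.

Now let $w$ be central of order $h$ and lie in $[\Gamma,\Gamma]$. Represent it by a product of commutators, and put $\cP_\lambda=\langle X\mid R,w^\lambda\rangle$ for $\lambda$ prime to $h$. By Lemma \ref{finite}, each complex with $\chi=2$ is equivalent to some $C(\cP_\lambda)$. If $\lambda\equiv\pm\mu\pmod h$, then $C(\cP_\lambda)$ and $C(\cP_\mu)$ differ by a change of basis in degree $2$.

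To separate the others we use Metzler's bias invariant \cite{Metzler}. As $H_2(\Gamma)=0$, the five term sequence identifies $H_2(G)$ with $\langle w\rangle=\Z/h$. In particular $h$ divides $|G|$. If $\chi(C)=2$, then $H_2(\Z\otimes_\Lambda C)\cong\Z$ maps onto $H_2(G)$. The image of a generator defines a homotopy invariant
\[b(C)\in(\Z/h)^\times/\{\pm1\}.\]
For $\cP_\lambda$ the last $2$--cell is such a generator, and Hopf's formula gives $b(C(\cP_\lambda))=\lambda$. This proves (i), and shows that $b$ is a complete invariant.

Suppose that $C$ and $C'$ have $\chi=2$ and invariants $(J,k)$ and $(J,dk)$. There is a chain map $C'\to C$ inducing the identity on $J$ and multiplication by $d$ on $\Z$. Multiplication by $\Sigma$ identifies $H_2(\Z\otimes_\Lambda C)$ naturally with the fixed submodule $J^G$, and likewise for $C'$. So the chain map induces an isomorphism on these groups, while it induces multiplication by $d$ on $H_2(G)$. Hence $b(C)=d\,b(C')$.

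By Theorem \ref{swan} and the completeness of $b$, it follows that $C(\cP_\lambda)$ and $C(\cP_\mu)$ have isomorphic modules exactly when $\lambda\equiv d\mu\pmod h$ for some $d$ with $(d,\Sigma)$ stably free. By Lemma \ref{occurs}, these modules are all the minimal elements of $\Omega_3(\Z)$. The statement about higher levels follows from Lemmas \ref{occurs} and \ref{higher}. This proves (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBMN} L. Bartholdi, M. R. Bridson, R. Mikhailov, J. Nicholson, \emph{Two-generator presentations with a relation gap}, arXiv:2610.23637.

\bibitem{Bass} H. Bass, \emph{Algebraic $K$--theory}, Benjamin, 1968.

\bibitem{Beyl} F. R. Beyl, \emph{The Schur multiplicator of metacyclic groups}, Proc. Amer. Math. Soc. 40 (1973), 413--418.

\bibitem{Browning} W. Browning, \emph{Homotopy types of certain finite CW--complexes with finite fundamental group}, thesis, Cornell University, 1978; \emph{Truncated projective resolutions over a finite group} and \emph{Finite CW--complexes of cohomological dimension 2 with finite abelian $\pi_1$}, ETH preprints, 1979.

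\bibitem{CR} C. M. Campbell, E. F. Robertson, \emph{A deficiency zero presentation for $SL(2,p)$}, Bull. London Math. Soc. 12 (1980), 17--20.

\bibitem{Dyer} M. N. Dyer, \emph{Homotopy classification of $(\pi,m)$--complexes}, J. Pure Appl. Algebra 7 (1976), 249--282.

\bibitem{ES} J. D. P. Evans, R. S\'anchez Gal\'an, \emph{Syzygy computations and the D(2)--problem for the metacyclic group $G(p,3)$}, arXiv:2607.15822.

\bibitem{Gaschutz} W. Gasch\"utz, \emph{Zu einem von B. H. und H. Neumann gestellten Problem}, Math. Nachr. 14 (1955), 249--252.

\bibitem{Gruenberg} K. W. Gruenberg, \emph{Homotopy classes of truncated projective resolutions}, Comment. Math. Helv. 68 (1993), 579--598.

\bibitem{GL} M. Gutierrez, M. P. Latiolais, \emph{Partial homotopy type of finite two-complexes}, Math. Z. 207 (1991), 359--378.

\bibitem{Hambleton} I. Hambleton, \emph{Two remarks on Wall's D2 problem}, Math. Proc. Cambridge Philos. Soc. 167 (2019), 361--368.

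\bibitem{Hedlund} G. A. Hedlund, \emph{Fuchsian groups and transitive horocycles}, Duke Math. J. 2 (1936), 530--542.

\bibitem{HN} T. Hofmann, J. Nicholson, \emph{Exotic presentations of quaternion groups and Wall's D2 problem}, arXiv:2507.15999.

\bibitem{HN2} T. Hofmann, J. Nicholson, \emph{Second homotopy modules and infinite homotopy stable classes of four-manifolds}, arXiv:2611.31642.

\bibitem{Ivanov} S. V. Ivanov, \emph{A six-cell counterexample to Wall's D(2) problem and its covers}, arXiv:2612.00660.

\bibitem{Johnson} F. E. A. Johnson, \emph{Stable modules and the D(2)--problem}, London Math. Soc. Lecture Note Ser. 301, Cambridge University Press, 2003.

\bibitem{JohnsonMeta} F. E. A. Johnson, \emph{Metacyclic groups and the D(2) problem}, World Scientific, 2021.

\bibitem{Latiolais} M. P. Latiolais, \emph{When homology equivalence implies homotopy equivalence for 2--complexes}, J. Pure Appl. Algebra 76 (1991), 155--165.

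\bibitem{Mannan} W. H. Mannan, \emph{Realizing algebraic 2--complexes by cell complexes}, Math. Proc. Cambridge Philos. Soc. 146 (2009), 671--673.

\bibitem{MO} W. H. Mannan, S. O'Shea, \emph{Minimal algebraic complexes over $D_{4n}$}, Algebr. Geom. Topol. 13 (2013), 3287--3304; arXiv:2308.12920.

\bibitem{MP} W. H. Mannan, T. Popiel, \emph{An exotic presentation of $Q_{28}$}, Algebr. Geom. Topol. 21 (2021), 2065--2084.

\bibitem{Metzler} W. Metzler, \emph{\"Uber den Homotopietyp zweidimensionaler CW--Komplexe und Elementartransformationen bei Darstellungen von Gruppen durch Erzeugende und definierende Relationen}, J. Reine Angew. Math. 285 (1976), 7--23.

\bibitem{MS} C. F. Miller III, P. E. Schupp, \emph{Some presentations of the trivial group}, Contemp. Math. 250 (1999), 113--115.

\bibitem{NichPer} J. Nicholson, \emph{On CW--complexes over groups with periodic cohomology}, Trans. Amer. Math. Soc. 374 (2021), 6531--6557.

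\bibitem{NichCanc} J. Nicholson, \emph{Cancellation for $(G,n)$--complexes and the Swan finiteness obstruction}, arXiv:2005.01664.

\bibitem{OpenAI} OpenAI, \emph{A counterexample to Wall's D(2) problem}, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem{PR} V. Platonov, A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Serre} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Swan} R. G. Swan, \emph{Periodic resolutions for finite groups}, Ann. of Math. 72 (1960), 267--291.

\bibitem{Vigneras} M.-F. Vign\'eras, \emph{Arithm\'etique des alg\`ebres de quaternions}, Lecture Notes in Math. 800, Springer, 1980.

\bibitem{Wall} C. T. C. Wall, \emph{Finiteness conditions for CW--complexes}, Ann. of Math. 81 (1965), 56--69.

\bibitem{Wamsley} J. W. Wamsley, \emph{The deficiency of metacyclic groups}, Proc. Amer. Math. Soc. 24 (1970), 724--726.

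\end{thebibliography}

\end{document}
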